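\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand\Sk{{\mathcal S}}
\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}

\title{Skein Modules of Atoroidal 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quotation}
Summary. The third (Homflypt) skein module of a handlebody is free, with one basic link for each unordered family of nontrivial conjugacy classes. We prove the same for every compact, oriented, irreducible and atoroidal 3-manifold, in particular for all hyperbolic and all spherical manifolds. If the coefficient of the smoothing is not inverted, these are exactly the manifolds whose skein module is free. The basic links run along closed geodesics and are found by minimizing length.
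\end{quotation}

Let $M$ be a compact, connected, oriented 3-manifold. Capping off a boundary sphere does not affect skein modules, so we assume that there are none. Put $\Lambda=\Z[h,\delta,u^{-1}]$, where $u=1-h\delta$.

\begin{defn}
$\Sk(M)$ is the $\Lambda$-module generated by the isotopy classes of oriented links in $M$, including the empty link, with relations
\begin{equation}\label{skein}
L_+=uL_-+hL_0,\qquad L\sqcup O=\delta L .
\end{equation}
Here $L_+,L_-,L_0$ is a Conway triple and $O$ is a trivial circle in a ball disjoint from $L$.
\end{defn}

The substitution $u=v^2$, $h=vz$ gives the usual Homflypt relation. The substitution $u=-x_0/x_2$, $h=-x_1/x_2$ gives the relation of Przytycki's module $\Sk_3(M)$ over $R=\Z[x_0^{\pm1},x_1^{\pm1},x_2^{\pm1}]$ \cite{P1}. Modulo $h$ a link depends only on its homotopy class. So $\Sk(M)/h\Sk(M)$ is the polynomial ring over $\Z$ on the conjugacy classes of $\pi_1M$, the trivial class being $\delta$.

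\begin{defn}
A monomial is a finite unordered family of nontrivial conjugacy classes of $\pi_1M$, with repetitions allowed. A system of representatives assigns to each monomial $\mu$ a link $E_\mu$ in the homotopy class $\mu$. The manifold $M$ is atoroidal if every subgroup $\Z^2\subset\pi_1M$ is conjugate into the group of a boundary torus.
\end{defn}

\begin{thm}\label{main}
The following conditions are equivalent:
\begin{itemize}
\item[(a)] $M$ is irreducible and atoroidal;
\item[(b)] some system of representatives is a basis of $\Sk(M)$;
\item[(c)] $\Sk(M)$ is free;
\item[(d)] multiplication by $h$ is injective on $\Sk(M)$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}
Let $M$ be irreducible and atoroidal.
\begin{itemize}
\item[(a)] $\Sk_3(M)$ is a free $R$-module. It has a basis consisting of the trivial knot and one link for each nonempty monomial.
\item[(b)] If $M\subset N$, where $N$ is also irreducible and atoroidal, and the inclusion is injective on conjugacy classes, then $\Sk_3(M)\to\Sk_3(N)$ is injective.
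\end{itemize}
\end{cor}

Part (a) is stated in \cite{P1} for $S^3$ (Theorem 3) and for the solid torus (Theorem 6, see \cite{HK,Tu}), and is conjectured there for handlebodies (Conjecture 7). It was proved for the product of a surface and an interval in \cite{P2}, for $\R P^3$ in \cite{Mr}, and for $L(p,1)$ in \cite{GM}. Part (b) proves the disk sum conjecture of \cite{P1} for irreducible atoroidal summands with connected boundaries of genus at least two.

The closest general results are those of Kalfagianni and Lin \cite{KL}, who expand links in atoroidal rational homology spheres as power series in the representatives, and of Kaiser \cite{Ka}, who develops the method for arbitrary $M$ and relates its obstructions to string topology. The method gives linear independence, but it does not by itself show that the series terminate. Kalfagianni asked whether the representatives can be chosen so that the reduction is finite (see \cite[Question 1]{Co}), and Cornwell \cite{Co} proved this for lens spaces. We know of no earlier proof of generation for a closed hyperbolic manifold, or for the Poincar\'e sphere. This is our main step, and it allows tori.

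\begin{thm}\label{gen}
Suppose that $M$ is a spherical space form, or has a metric of nonpositive curvature with strictly convex (possibly empty) boundary. Then some system of representatives generates $\Sk(M)$.
\end{thm}

The proof adapts Birkhoff's curve shortening to linear combinations of links. A different use of Morse theory of multiloops in the study of Hecke algebras appears in \cite{HKTY}.

Links will be piecewise smooth and homotopies will be in general position. A homotopy from $L$ to $L'$ thus gives
\begin{equation}\label{hom}
L=u^kL'+h\sum_i\pm u^{k_i}L_0^i,
\end{equation}
where the $L_0^i$ are the smoothings of the double points that occur. General position, rounding of corners and smoothing can be achieved with an arbitrarily small change of length.

\medskip
{\bf Relative skein modules of a ball.}\ \
Call a closed metric ball $B$ in the interior of a Riemannian 3-manifold \emph{small} if $\partial B$ is strictly convex and any two points of $B$ are joined by a unique shortest geodesic, which lies in $B$ and has no conjugate points. All balls of sufficiently small radius are small. Choose inputs $a_1,\dots,a_n$ and outputs $b_1,\dots,b_n$ on $\partial B$ in general position. For a permutation $\sigma$, let $T_\sigma$ be the tangle formed by the geodesic chords $a_ib_{\sigma(i)}$. Let $\Sk(B)$ be the module of tangles with these endpoints, modulo (\ref{skein}).

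\begin{lemma}\label{ball}
\begin{itemize}
\item[(a)] The $T_\sigma$ form a basis of $\Sk(B)$.
\item[(b)] A tangle of length $<\ell$ is a combination of those $T_\sigma$ that have length $<\ell$.
\item[(c)] Let $D$ be a properly embedded disk that misses the endpoints and meets each chord transversally, at most once. A tangle that meets $D$ transversally in $k$ points is a combination of those $T_\sigma$ that meet $D$ in at most $k$ points.
\end{itemize}
\end{lemma}

Proof: Step 1. For given endpoints, (a) implies (b) and (c). Let $F$ be generated by all tangles of length $<\ell$, and $W$ by the $T_\sigma$ among them. In each component of a tangle, replace a growing initial segment by the shortest geodesic. This homotopy does not increase length. It ends at some $T_\sigma$ together with constant loops, which we replace by tiny circles. By (\ref{hom}), $F\subset W+hF$. The image of $F$ in the free module $\Sk(B)/W$ is therefore divisible by every power of $h$, so it is zero.

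For (c), argue in the same way with a homotopy that never increases the number of points on $D$. To obtain one, remove successively the arcs with both ends on $D$, and then straighten in the two half-balls.

Step 2. Part (a) holds if the endpoints lie on a very small circle in $\partial B$. Represent tangles by diagrams in the disk bounded by this circle. The chords project to nearly straight segments, so $T_\sigma$ has the fewest crossings among the diagrams with pairing $\sigma$. Take any such diagram, with $c$ crossings. By changing crossings we can make both it and $T_\sigma$ descending. Hence it equals $u^j\delta^kT_\sigma$ modulo diagrams with fewer than $c$ crossings, and the $T_\sigma$ generate. They are independent because the module has rank $n!$ (\cite{MT}, \cite[Example 10]{P1}).

Step 3. Move the endpoints to the given position, identifying the modules by an isotopy of $B$. By moving the ends of a chord we can displace an interior point of it in any normal direction. So along a generic path there are finitely many exceptional moments, at which each $T_\sigma$ undergoes at most one crossing change.

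Suppose that (a) holds just before such a moment, and let $\ell_\sigma$ be the length of $T_\sigma$ at that moment. The smoothing of a double point of $T_\sigma$ can be made strictly shorter than $\ell_\sigma$ by cutting its two corners. Apply (b) just before the moment. It shows that the smoothing is a combination of the old $T_\tau$ with $\ell_\tau<\ell_\sigma$. The new tangles are thus related to the old ones by a triangular matrix with powers of $u$ on the diagonal, and (a) persists. \qed

\medskip
{\bf Shortest links.}\ \
Give $M$ any Riemannian metric with strictly convex boundary. Closed geodesics are oriented. One is \emph{prime} if it is not a proper iterate. The iterate $\gamma^n$ of a prime $\gamma$ has \emph{multiplicity} $n$. A \emph{geodesic cycle} is a finite, possibly empty, sum $\Gamma=\sum m_i\gamma_i$ of distinct prime closed geodesics with integers $m_i>0$. Its length is $\sum m_i\,\mathrm{length}(\gamma_i)$. A link is \emph{near} $\Gamma$ if its components are $C^1$-close to iterates of the $\gamma_i$, with total multiplicities $m_i$.

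\begin{prop}\label{min}
Let $W$ be a proper submodule of $\Sk(M)$, and let $\ell$ be the infimum of the lengths of links not in $W$. There is a geodesic cycle $\Gamma$ of length $\ell$ and there are links not in $W$ arbitrarily near $\Gamma$.
\end{prop}

Proof: Step 1. Pushing a link out of a thin collar of $\partial M$ along the normals does not increase its length. Cover the complement of the collar by finitely many open balls $B(p_i,\eta)$, with $\eta$ so small that the concentric balls of radius up to $5\eta$ are small.

Take a link $L\notin W$ outside the collar, of length $<\ell+\epsilon\le\ell+1$. By the coarea formula, some sphere about $p_1$ of radius between $\eta$ and $2\eta$ is transverse to $L$ and meets it in at most $(\ell+1)/\eta$ points. Move these points slightly into general position and apply Lemma \ref{ball}(b). At least one of the resulting links is not in $W$. It has length $<\ell+\epsilon$ and consists of chords inside the sphere.

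Repeat this for $p_2,p_3,\dots$. When a point to be moved lies on a geodesic edge, make it a new vertex and keep the adjacent edges geodesic. In the end nothing remains of the original arcs. We obtain a geodesic polygon outside $W$, of length $<\ell+\epsilon$, with a number of vertices bounded independently of $\epsilon$. As $\epsilon\to0$, a subsequence $L_n$ converges to a system $\Gamma_0$ of closed geodesic polygons of length $\ell$. Its edges may overlap or degenerate to points.

Step 2. About the limits of the vertices take disjoint small balls of radius $\eta'$, each of which meets $\Gamma_0$ in a union of radii. Apply Lemma \ref{ball}(a) to $L_n$ in these balls. We get links $L_n'\notin W$ that consist of chords in the balls and agree with $L_n$ outside, up to perturbations tending to zero. Pass to a convergent subsequence, with limit $\Gamma$.

Each limiting chord has length at most $2\eta'$, and there is one chord for every two radii of $\Gamma_0$. But the length of $\Gamma$ is at least $\ell$, by the definition of $\ell$. So every limiting chord is a diameter, and it continues the adjacent edges without a corner. Thus $\Gamma$ is a geodesic cycle of length $\ell$. After rounding corners, $L'_n$ converges to it in the $C^1$ sense. \qed

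\medskip
A closed $m$-braid in $\R/\Z\times\C$ is an $m$-valued function $w(t)$ with distinct values, oriented by increasing $t$. Let $\mathcal C_m$ be the submodule of the skein module of the solid torus generated by the closed $m$-braids.

Identify the normal bundle of each prime closed geodesic with $\R/\Z\times\C$, preserving orientation, so that the parallel fields are $ce^{2\pi is_0t}$ for a constant $s_0$. The links near $\Gamma=\sum m_i\gamma_i$ then have the form $\exp\beta$, where $\beta=(\beta_i)$ is a system of $C^1$-small closed $m_i$-braids. Let $\ell$ be the length of $\Gamma$, and let $F_\ell\subset\Sk(M)$ be generated by the links of length $<\ell$.

\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] For links sufficiently near $\Gamma$, the class $\langle\beta\rangle$ of $\exp\beta$ in $\Sk(M)/F_\ell$ depends, up to a power of $u$, only on the isotopy classes of the closed braids $\beta_i$.
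\item[(b)] Let $G(\Gamma)$ be the submodule generated by all $\langle\beta\rangle$. To generate it, it suffices to let each $\beta_i$ run over a set of closed braids that generates $\mathcal C_{m_i}$.
\end{itemize}
\end{lemma}

Proof: (a) By scaling in $\C$, two isotopic small systems are isotopic through small systems. Under $\exp$ this isotopy becomes a homotopy. By (\ref{hom}) it suffices to show that its smoothings lie in $F_\ell$.

If this fails arbitrarily near $\Gamma$, there are systems tending to zero whose images have one double point, with smoothing not in $F_\ell$. We may assume that the two preimages of the double point converge. Their limits are distinct, because $\exp$ is locally injective along the zero section. The $\gamma_i$ are prime and distinct, so these limits give two different unit tangent vectors $d_1,d_2$ of $\Gamma$ at one point $p$.

Choose a linear form $\varphi$ on $T_pM$ that is nonzero on all directions of $\Gamma$ at $p$ and has $\varphi(d_1)>0>\varphi(d_2)$. Fix a ball about $p$, of radius $\eta$, that meets $\Gamma$ in $n$ diameters, counted with multiplicity. Use normal coordinates, and let $D$ be the level disk of $\varphi$ through the double point. If $\eta$ is small, chords are close to Euclidean segments, and Lemma \ref{ball}(c) applies far enough along the sequence.

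The two branches cross $D$ in opposite directions, so the smoothing meets $D$ in only $n-2$ points. It is therefore a combination of links made of chords in the ball, each having a chord with both ends on one side of $D$. Such a chord is shorter than $2\eta$ by a fixed amount, since the ends of each diameter are on opposite sides. Eventually all these links have length $<\ell$, a contradiction.

(b) Perturb the $\gamma_i$ slightly to an embedded link. Inserting closed braids in a thin tubular neighborhood of it defines a linear map $\bigotimes\mathcal C_{m_i}\to\Sk(M)/F_\ell$. By (a), its image is $G(\Gamma)$. \qed

\medskip
{\bf Closed braids in a solid torus.}\ \
We use the following form of the theorem of \cite{HK,Tu} (see also \cite{GP}): $\mathcal C_m$ is generated by split unions of the closures of the braids $\sigma_1\cdots\sigma_{d-1}$, $d\ge1$. By symmetry the same holds with their mirror images. If all closed geodesics of $M$ are isolated minima of length, this is enough. In general we need generators adapted to a slope.

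Fix an irrational number $s$. Let $r_n$ and $r_n'$ be the nearest and the second nearest elements of $\frac1n\Z$ to $s$. For small $\epsilon>0$,
$$K_n(t)=e^{2\pi ir_nt}+\epsilon e^{2\pi ir_n't},\qquad t\in\R/n\Z,$$
is a connected closed $n$-braid. If $r_n=j/k$ in lowest terms, it is a cable with $n/k$ strands of the torus knot $e^{2\pi ir_nt}$. We call $r_n$ its \emph{slope}.

Given a partition $\lambda=(n_1,\dots,n_l)$, order the parts so that $|r_{n_1}-s|\le\dots\le|r_{n_l}-s|$, and put
$$K_\lambda=c_1K_{n_1}\cup\dots\cup c_lK_{n_l},\qquad c_1>\dots>c_l>0,$$
with $\epsilon$ sufficiently small. Thus the slope nearest to $s$ is outermost. Equal distances from $s$ mean equal slopes, and cables of equal slope can be exchanged by an isotopy. So the closed braid $K_\lambda$ is well defined.

\begin{lemma}\label{braid}
For every irrational $s$, the $K_\lambda$ with $|\lambda|=m$ generate $\mathcal C_m$.
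\end{lemma}

Proof: We use induction on $m$. Suppose that they generate a proper submodule $W$. For $\rho\ge0$ put
$$Q_\rho(\beta)=\int_0^1\sum_{w\in\beta}\bigl(|\dot w-2\pi isw|^2-4\pi^2\rho^2|w|^2\bigr)\,dt .$$
On $ce^{2\pi irt}$ this is a positive multiple of $|c|^2((r-s)^2-\rho^2)$, and different frequencies are orthogonal. Let $\rho$ be the infimum of those $\rho'$ for which some closed braid outside $W$ has $Q_{\rho'}<0$. Then
\begin{equation}\label{neg}
\text{every closed $m$-braid with $Q_\rho<0$ lies in $W$.}
\end{equation}

Step 1. Put $\omega=2\pi\rho'>0$. On an interval about $t_0$ of length $<\pi/\omega$, use the coordinates
$$\tau=\omega^{-1}\tan\omega(t-t_0),\qquad V=e^{-2\pi ist}w/\cos\omega(t-t_0).$$
They turn $Q_{\rho'}$ into $\int\sum|V_\tau|^2d\tau$ plus boundary terms, and its extremals into straight lines. For $\omega=0$ take the limiting coordinates.

Consider a box $[\tau_0,\tau_1]\times D^2$ with generic inputs at the bottom and outputs at the top. The straight braids form a basis of its skein module. Indeed, after squeezing $D^2$, a perturbation too small to change these braids moves the endpoints onto a round sphere, and Lemma \ref{ball}(a) applies. The linear homotopy of a braid to a straight one does not increase $Q_{\rho'}$, and its smoothings are again braids. So Step 1 of Lemma \ref{ball} shows that a braid with $Q_{\rho'}<c$ is a combination of straight braids with $Q_{\rho'}<c$.

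Step 2. Take $\beta_n\notin W$ with $Q_{\rho_n}(\beta_n)<0$ and $\rho_n\to\rho$. By Step 1 we may assume that $\beta_n$ consists of extremals over each interval of a fixed fine subdivision of $\R/\Z$. Scale it so that $\sup|w|=1$. A subsequence converges to a nonzero system $\beta_0$ of broken extremals with $Q_\rho(\beta_0)\le0$.

About the points of $\beta_0$ over the subdivision points take disjoint small boxes. Choose them so that every strand of $\beta_0$ meeting a box runs from its bottom through its center to its top. Straighten $\beta_n$ in these boxes to get $\beta_n'\notin W$, and let $\beta_\infty$ be a subsequential limit. Each limiting chord has action $Q_\rho$ at most that of the broken path through the center with the same ends, with equality only if the two coincide. Hence $Q_\rho(\beta_\infty)\le Q_\rho(\beta_0)\le0$. By (\ref{neg}) equality holds. So $\beta_\infty$ is nonzero and consists of unbroken closed extremals.

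For $\rho=0$ the extremals are $(c+c't)e^{2\pi ist}$, and no nonzero one closes up. For $\rho>0$ they are $c_+e^{2\pi i(s+\rho)t}+c_-e^{2\pi i(s-\rho)t}$. At most one of $s\pm\rho$ is rational. So exactly one is, say $r=j/k$ in lowest terms, and every component of $\beta_\infty$ has the form $ce^{2\pi irt}$. These curves are the fibers of a Seifert fibration of the solid torus.

Step 3. For large $n$, $\beta_n'$ lies in thin tubes about the core and about finitely many other fibers, and fewer than $m$ of its strands are near the core. Expand the part near the core in the $K_{\lambda'}$, by induction. In each other tube, use the product structure given by the fibers and expand in split unions of closures of $(\sigma_1\cdots\sigma_{d-1})^{\pm1}$, with the sign of $s-r$.

Move the components of these split unions to fibers at different radii. We find a closed braid $\beta\notin W$ that consists of some $K_{\lambda'}$ near the core and of cables
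$$ce^{2\pi irt}+\epsilon e^{2\pi i(r\pm1/n)t},\qquad t\in\R/n\Z,\quad n=dk .$$

If $r\ne r_n$ for one of these cables, then $|r\pm1/n-s|<\rho$, and that cable has $Q_\rho<0$. Make the other cables much thinner and $K_{\lambda'}$ much smaller. Then $Q_\rho(\beta)<0$, contrary to (\ref{neg}). The same happens if the outermost slope of $K_{\lambda'}$ is nearer to $s$ than $r$ is: make all cables very thin and all remaining components of $K_{\lambda'}$ very small. In the only case left, $\beta$ is one of the $K_\lambda$. This is again a contradiction. \qed

\medskip
{\bf Generators.}\ \
Let $M$ be as in Theorem \ref{gen}. Call a closed geodesic \emph{optimal} if it is not contractible, is shortest in its free homotopy class, and has the least multiplicity among the shortest ones. Every nontrivial class contains one. Call two prime closed geodesics \emph{equivalent} if they are joined by a path of prime closed geodesics of constant length.

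\begin{lemma}\label{geo}
\begin{itemize}
\item[(a)] If $\gamma^n$ and $\gamma'^{\,n}$ are optimal and homotopic, then the primes $\gamma$ and $\gamma'$ are equivalent.
\item[(b)] Every prime $\gamma$ has a bounded interval $I\subset\R$, possibly empty or a point, with the following properties.
\begin{itemize}
\item[(i)] If $\gamma^n$ is not optimal, then $I$ meets $\frac1n\Z$.
\item[(ii)] Let $r=j/k\in I$ be in lowest terms. There are arbitrarily small $c\ne0$ such that the curve $\tau=\exp(ce^{2\pi irt})$, $t\in\R/k\Z$, either is shorter than $\gamma^k$, or is a geodesic of the same length and $k>1$.
\end{itemize}
\end{itemize}
\end{lemma}

Proof: Let $f\neq1$ be a deck transformation. Let $Y$ be the set of oriented geodesics of the universal cover along which $f$ translates by its minimal displacement. The stabilizer of $y\in Y$ is cyclic and contains $f$, so it lies in the centralizer $Z$ of $f$. The larger the stabilizer, the larger the multiplicity of the corresponding closed geodesic. Let $Y^0$ be the set of points whose stabilizer acts trivially on $Y$. For (a) it suffices to show that $Y^0/Z$ is nonempty and path connected.

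\emph{Nonpositive curvature.} Every closed geodesic is noncontractible and shortest in its class. The set $Y$ is convex, and any two of its members bound a flat strip \cite[II.2.13, II.6.8]{BH}. So $Y$ is a point, an interval or a surface, and its members are exponentials of parallel normal fields along any one of them, $y$. An element that stabilizes $y$ rotates these fields. It therefore acts trivially on $Y$ or fixes only $y$. Thus $Y\setminus Y^0$ is discrete. If $Y$ is a surface, $Y^0$ is connected. If $Y$ is an interval, the points outside $Y^0$ are centers of reflections, and $Y^0/Z$ is connected. This proves (a).

If some $\gamma^n$ is not optimal, a flat strip joins its lift to a lift of a homotopic geodesic of smaller multiplicity. The strip is swept out by multiples of a parallel field $ce^{2\pi is_0t}$. Hence $s_0\in\frac1n\Z\setminus\Z$, and $I=\{s_0\}$ has the required properties. If every iterate is optimal, take $I=\emptyset$.

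\emph{Spherical case.} Let $f\in SO(4)$ have rotation angles $0<\theta_1\le\theta_2\le\pi$. Its minimal displacement is $\theta_1$. The set $Y$ is a point if $\theta_1<\theta_2$, the base $S^2$ of a Hopf fibration if $\theta_1=\theta_2<\pi$, and $S^2\times S^2$ if $f=-1$. In the last two cases $Z$ lies in the connected group $U(2)$ or $SO(4)$, so it acts on $Y$ by orientation-preserving isometries. Then $Y\setminus Y^0$ has codimension at least two, and (a) follows.

For (b), let $\gamma$ lift to the circle $z_2=0$, with stabilizer generated by
$$g(z_1,z_2)=(e^{2\pi i/p}z_1,e^{2\pi iq/p}z_2).$$
In the trivialization with $s_0=-q/p$, the curve $\tau$ with $c>0$ lifts to $(\cos c\,e^{i\theta},\sin c\,e^{i(q+pr)\theta})$. It is shorter than $\gamma^k$ if $|q+pr|<1$, and it is a great circle if $|q+pr|=1$. Let $I$ be the interval $|q+pr|\le1$, with any integer endpoints removed. Then (ii) holds.

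Suppose that $I$ misses $\frac1n\Z$. Then $|nq/p+j|\ge n/p$ for all integers $j$. So $2n\le p$ and $g^n$ has $\theta_1=2\pi n/p$. Hence $\gamma^n$ is shortest in its class, and it is the only shortest geodesic if $\theta_1<\theta_2$. If $\theta_1=\theta_2$, an endpoint of $I$ lies in $\frac1n\Z$. It must be an integer, so $q\equiv\pm1\pmod p$. If moreover $\theta_1<\pi$, then $g$ preserves every member of $Y$, so no multiplicity is less than $n$. If $\theta_1=\pi$, both endpoints lie in $\frac1n\Z$ and so are integers. They differ by $2/p=1/n$, whence $n=1$. In each case $\gamma^n$ is optimal. \qed

\medskip
Proof of Theorem \ref{gen}: Step 1. Choose a \emph{preferred} member in each equivalence class of prime closed geodesics. By Lemma \ref{geo}(a), each nontrivial free homotopy class contains exactly one optimal iterate of a preferred geodesic.

For each preferred $\gamma$ and each $m$, choose an irrational $s$ such that, among fractions with denominator at most $m$, those in $I$ are nearer to $s$ than those outside $I$. A number close to the midpoint of the extreme such fractions in $I$ will do. Use this $s$ to define the braids $K_\lambda$, $|\lambda|=m$, about $\gamma$.

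A monomial $\mu$ now determines a cycle $\sum m_i\gamma_i$ of preferred geodesics and partitions $\lambda_i$ of $m_i$, such that $\gamma_i^n$ is optimal for every part $n$ of $\lambda_i$. All such data arise in this way. Let $E_\mu$ be a link sufficiently near this cycle with braids $K_{\lambda_i}$. Let $W$ be generated by the $E_\mu$, and suppose that $W\ne\Sk(M)$. With $\ell$ as in Proposition \ref{min}, we have $F_\ell\subset W$, and some cycle $\Gamma=\sum m_i\gamma_i$ of length $\ell$ has $G(\Gamma)\not\subset W/F_\ell$. Choose it with $\sum m_i$ least.

Step 2. We may assume that all $\gamma_i$ are preferred. Indeed, move one $\gamma_i$ along a path towards the preferred equivalent geodesic, and let $\Gamma_t$ be the resulting cycles. For $t$ close to $t_0$, the links very near $\Gamma_t$ are near $\Gamma_{t_0}$, so $G(\Gamma_t)\subset G(\Gamma_{t_0})$. Equality holds unless the moving geodesic coincides with another $\gamma_j$ at time $t_0$, because otherwise every system of braids for $\Gamma_{t_0}$ can be realized very near $\Gamma_t$.

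Follow the path until it ends or first reaches another $\gamma_j$. This does not decrease $G$ or change $\sum m_i$. It either makes one more geodesic preferred or reduces the number of distinct geodesics. So the process terminates.

Step 3. By Lemmas \ref{local}(b) and \ref{braid}, some $\langle K_{\lambda_1},K_{\lambda_2},\dots\rangle$ is not in $W/F_\ell$. Then, say, $\lambda_1$ has a part $n$ with $\gamma_1^n$ not optimal. By Lemma \ref{geo}(b)(i) and the choice of $s$, we have $r_n\in I$. Hence the slope $j/k$ of the outermost component of $K_{\lambda_1}$ also lies in $I$. Let this component have $dk$ strands.

Take $\tau$ very near $\gamma_1^k$ as in Lemma \ref{geo}(b)(ii). Realize our system of braids with the outermost component much nearer still to $\tau^d$, and all other components equally near the $\gamma_i$. If $\tau$ is shorter than $\gamma_1^k$, the link lies in $F_\ell$. Otherwise $\tau$ is a geodesic and $k>1$. It is prime, because it comes from an embedded connected braid. The class of the link then lies in $G(\Gamma-dk\gamma_1+d\tau)$, and this cycle has smaller total multiplicity. Both cases are impossible. \qed

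\medskip
{\bf Linear independence.}\ \
Rewrite the first relation in (\ref{skein}) as
\begin{equation}\label{jump}
L_+-L_-=h(L_0-\delta L_-).
\end{equation}
For a homotopy $\Phi$ with crossing changes of signs $\epsilon_i$, put
$$\Theta(\Phi)=\sum_i\epsilon_i(L_0^i-\delta L_-^i)\in\Sk(M).$$
The next argument is that of \cite{KL,Ka}. We include it in order to have it over $\Lambda$ and with boundary.

\begin{prop}\label{ind}
If $M$ is irreducible and atoroidal, every system of representatives is linearly independent in $\Sk(M)$.
\end{prop}

Proof: Let $V$ be the free $\Lambda$-module on the monomials. Since $\bigcap h^nV=0$, it suffices to construct homomorphisms $P_n:\Sk(M)\to V/h^nV$ with $P_n(E_\mu)=\mu$. Start with $P_0=0$. Given a link $L$, choose a homotopy $\Phi$ to $L$ from some $E_\mu\sqcup O\sqcup\dots\sqcup O$ with $k$ trivial circles, and set
$$P_{n+1}(L)=\delta^k\mu+hP_n(\Theta(\Phi)).$$
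Suppose that this is well defined. It reduces to $P_n$ by (\ref{jump}), and so it satisfies (\ref{jump}). It also satisfies the relation for $L\sqcup O$, since $\Phi$ can be made to miss a ball. It remains to show that $X(\Phi)=hP_n(\Theta(\Phi))$ vanishes when $\Phi$ is closed. The group $V/h^{n+1}V$ has no integer torsion, so we may replace $\Phi$ by a power. In particular we may assume that it is a loop of parametrized maps.

In a generic two-parameter family of maps, the curves of singular links end at kinks and cross at links with two double points \cite[Proposition 2.1.1]{KL}. At a kink, $L_0=\delta L_-$. With two double points, the contribution to $X$ of the first changes, when the second is switched, by
$$h^2P_n(L_{00}-\delta L_{0-}-\delta L_{-0}+\delta^2L_{--}).$$
This is symmetric in the two points. So $X$ depends only on the free homotopy class of the loop, and it is a homomorphism on the fundamental group of the space of maps.

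As $\pi_2M=0$, that group is the product of the centralizers of the classes of the components. Consider a loop that moves only one component, of class $g$, by an element $t$ commuting with $g$. We show that a power of it is freely homotopic to an isotopy of links, so that $X=0$.

If $g=1$, carry a tiny circle along $t$. If a positive power of $t$ lies in $\langle g\rangle$, that power is a rotation of the parameter. Otherwise $\pi_1M$ is infinite, hence torsion free, and $\langle g,t\rangle\cong\Z^2$. Put the component in a collar of the corresponding boundary torus and move it by translations of that torus. \qed

\medskip
{\bf Spheres and tori.}\ \
Let $f:S^1\times S^1\to M$ be a map, regarded as a closed homotopy of a loop $K$. Let $J$ be a loop transverse to $f$. At each intersection point $p$, of sign $\epsilon_p$, let $J\cdot_pK$ be the product of $J$ and the current position of $K$, both based at $p$. Put
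$$\{f,J\}=\sum_p\epsilon_p[J\cdot_pK]$$
in the free abelian group on conjugacy classes. This is the string bracket of \cite{CS}. Its role as an obstruction appears in \cite{Ka}, and the idea that it detects the torus decomposition appears in \cite{CG}.

\begin{lemma}\label{br}
If $h$ is injective on $\Sk(M)$, then $\{f,J\}=0$ for all $f$ and $J$.
\end{lemma}

Proof: By (\ref{jump}), $h\Theta(\Phi)=0$ for every closed homotopy $\Phi$, so $\Theta(\Phi)=0$. Apply this to $f$, and to $f$ with the fixed component $J$ added. In the polynomial ring $\Sk(M)/h\Sk(M)$ the self-crossings of $K$ contribute $[J]\Theta(f)=0$ to the second equation. What remains is $\{f,J\}=(\sum_p\epsilon_p)\,\delta[J][K]$. The two sides have degrees one and three, so both vanish. \qed

\begin{prop}\label{tor}
Unless $M$ is irreducible and atoroidal, some $\{f,J\}$ is nonzero.
\end{prop}

Proof: If $M$ has a nonseparating sphere or torus, take a map $f$ of degree one onto it and a loop $J$ that crosses it once. Assume from now on that it has none.

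Suppose that $M$ is reducible. By the Poincar\'e conjecture some sphere splits $\pi_1M$ as $A*B$ with nontrivial elements $a\in A$, $b\in B$. Let $J$ represent $ab$ and cross the sphere twice. Let $K$ also represent $ab$, and let $f$ sweep a small arc of $K$ over the sphere. Then $\{f,J\}=\pm([abab]-[a^2b^2])\ne0$, since the cyclically reduced lengths differ.

Now let $M$ be irreducible. By geometrization (see \cite{AFW,Kap}), a minimal family of incompressible tori cuts it into pieces that are Seifert fibered, or hyperbolic with cusps at their boundary tori. There are three cases.

\emph{Case 1. Some piece $X$ is Seifert fibered over a hyperbolic orbifold or a closed Euclidean orbifold.} Take a finite regular cover of the base by an orientable surface $F$, with deck group $\Delta$. Let $H$ be the first homology of $F$ with its boundary capped off. We can arrange that $H\neq0$ and that $\Delta$ acts faithfully on $H$. In the hyperbolic case take $F$ of genus at least two. In the Euclidean case use the subgroup of all translations. Let $X'\to F$ be the induced circle bundle, a regular cover of $X$ with group $\Delta$.

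Choose $c,j_0\in H$ with trivial stabilizers and with $c\cdot j_0\ne0$, and put $j=Nj_0$. For large $N$ we have $j+c\ne0$, and $g'(j+gc)=j+c$ holds only for $g=g'=1$. Take loops $K',J'$ in $X'$ over the classes $c,j$, and let $f'$ rotate $K'$ once along the fibers. Let $f,J$ be their images in $X$.

The intersections of $f$ with $J$ correspond to those of the translates $gf'$ with $J'$. The resulting loops lift to loops of class $j+gc$. Those with $g=1$ have total coefficient $\pm c\cdot j\ne0$, and in $X$ they are not homotopic to any of the others. They are not peripheral in $X$, because $j+c\neq0$. So they are not homotopic to the others in $M$ either, and $\{f,J\}\ne0$.

If Case 1 does not occur, all the pieces are atoroidal. Since $M$ is not, the family contains a torus $T$. Each adjacent piece is hyperbolic or is the twisted $I$-bundle over the Klein bottle. Write $\pi_1M=A*_CB$, where $C=\pi_1T$. For $c\in C\setminus\{1\}$, let $f$ be a covering of $T$ with $K$ in the class $c$.

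\emph{Case 2. The piece on the side of $A$, say, is hyperbolic.} Take $a\notin C$ in its group. Then $C\cap aCa^{-1}=1$. In the group of the other piece take $b\notin C$, and choose $c\in C$ not commuting with $b$. For $J=ab$, the bracket is a nonzero multiple of $[cab]-[acb]$.

If these classes were equal, the conjugacy theorem for amalgams \cite[Theorem 4.6]{MKS} would give $cab=e\,acb\,e^{-1}$ with $e\in C$. Then
$$a^{-1}e^{-1}ca=cbe^{-1}b^{-1}\in A\cap B=C .$$
So $e=c$, and $c$ commutes with $b$. This is a contradiction.

\emph{Case 3. Both pieces are twisted $I$-bundles.} Elements $a\in A\setminus C$ and $b\in B\setminus C$ act on $C=\Z^2$ by reflections $\alpha,\beta$. The map $\phi=\alpha\beta$ is Anosov, since otherwise $M$ would be Seifert fibered. For $J=(ab)^n$ the bracket is a nonzero multiple of
$$[c(ab)^n]-[c(ba)^n]=[c(ab)^n]-[\alpha(c)(ab)^n].$$
The quotient $\pi_1M/C$ is infinite dihedral, so a conjugating element would have to lie in $C\langle ab\rangle$. The two classes therefore agree only if $(\alpha-\phi^i)c$ vanishes in $C_n=C/(\phi^n-1)C$ for some $0\le i<n$.

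Now $\phi^{-i}\alpha$ is conjugate to $\alpha$ or $\beta$ by a power of $\phi$. So the image of $\alpha-\phi^i$ is generated by some $\phi^je$, where $e$ generates the image of $\alpha-1$ or of $\beta-1$. If $e$ has order $N$ in $C_n$, then $|C_n|\le N^2|\det(e,\phi e)|$. As $|C_n|$ grows exponentially, $N>n$ for large $n$. The unsuitable $c$ then form $n$ subgroups, each of index greater than $n$, and these do not cover $C$. \qed

\medskip
Proof of Theorem \ref{main}: The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) are clear, and (d)$\Rightarrow$(a) follows from Lemma \ref{br} and Proposition \ref{tor}.

Assume (a). By Proposition \ref{ind} it suffices to check that Theorem \ref{gen} applies. If $M$ is closed, it is spherical or hyperbolic by Perelman's theorem. For the solid torus take a tube about a hyperbolic geodesic. For $T^2\times I$ and the twisted $I$-bundle over the Klein bottle take $dt^2+\cosh^2t\,g_0$ with $g_0$ flat.

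In the remaining cases, Thurston's theorem gives a geometrically finite hyperbolic structure on the interior whose cusps are exactly the boundary tori \cite{Kap}. Take a smooth, strictly convex neighborhood of the convex core. In each cusp, with metric $dt^2+e^{-2t}g_0$ for $t\ge0$, replace $e^{-t}$ by a positive convex function $\psi$ that agrees with it near $0$ and has $\psi'(1)>0$. Cut at $t=1$. The new curvatures $-\psi''/\psi$ and $-(\psi'/\psi)^2$ are nonpositive, and the boundary is strictly convex. \qed

\medskip
Proof of Corollary \ref{cor}: The module $\Sk(M)\otimes R$ is obtained from $\Sk_3(M)$ by adjoining the empty link, with $O=\delta\emptyset$. Since $\delta$ is not a zero divisor in $R$, $\Sk_3(M)$ embeds in it. The image is the kernel of the map to $R/\delta R$ that sends $\emptyset$ to $1$ and all other links to $0$. This kernel has the basis stated in (a). In (b), the basis of $\Sk(M)$ maps to part of a system of representatives for $N$. Apply Proposition \ref{ind} and the flatness of $R$ over $\Lambda$. \qed

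\medskip
Przytycki conjectured that the Homflypt module of a submanifold of a rational homology sphere without closed oriented incompressible surfaces is free and isomorphic to the symmetric algebra on the nontrivial conjugacy classes \cite[Conjecture IX.4.6]{P3}. Theorem \ref{main} proves this except for the Seifert fibered manifolds that contain a nonperipheral $\Z^2$, such as the Brieskorn sphere $\Sigma(2,3,7)$. For these it shows that the statement over $\Lambda$ is false. Moreover, $\Theta(\Phi)$ gives a relation among the initial values of any Homflypt power series. So the Seifert fibered case of \cite[Theorem A]{KL} cannot hold as stated when $\pi_1M$ is infinite. We do not decide whether the module of such a manifold becomes free, on some other basis, once $h$ is inverted.

It is also conjectured in \cite{P1} that one link for each monomial generates $\Sk_3(M)$ for every $M$, the links being layered in a Heegaard handlebody. Theorem \ref{gen} gives generation with links along geodesics instead. By Leeb's theorem \cite{Le}, after attaching a flaring collar, it covers all irreducible manifolds with empty or toral boundary apart from some closed graph manifolds, among which we count the Seifert fibered and Sol manifolds. We have not proved generation for the remaining manifolds, in particular for reducible ones.

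\begin{thebibliography}{HKTY}
\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-Manifold Groups}, European Math. Soc., 2015.
\bibitem[BH]{BH} M. Bridson, A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem[CG]{CG} M. Chas, S. Gadgil, The extended Goldman bracket determines intersection numbers for surfaces and orbifolds, Algebr. Geom. Topol. 16 (2016).
\bibitem[CS]{CS} M. Chas, D. Sullivan, String topology, arXiv:math/9911159.
\bibitem[Co]{Co} C. Cornwell, A polynomial invariant for links in lens spaces, arXiv:1002.1543.
\bibitem[GM]{GM} B. Gabrov\v sek, M. Mroczkowski, The HOMFLYPT skein module of the lens spaces $L_{p,1}$, Topology Appl. 175 (2014).
\bibitem[GP]{GP} M. Geck, G. Pfeiffer, On the irreducible characters of Hecke algebras, Adv. Math. 102 (1993).
\bibitem[HKTY]{HKTY} K. Honda, R. Krutowski, Y. Tian, T. Yuan, Morse theory of loop spaces and Hecke algebras, preprint, 2025.
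\bibitem[HK]{HK} J. Hoste, M. Kidwell, Dichromatic link invariants, Trans. Amer. Math. Soc. 321 (1990).
\bibitem[Ka]{Ka} U. Kaiser, HOMFLYPT skein theory, string topology and 2-categories, arXiv:2005.00494.
\bibitem[KL]{KL} E. Kalfagianni, X.-S. Lin, The HOMFLY polynomial for links in rational homology 3-spheres, Topology 38 (1999). We cite the version arXiv:q-alg/9509010.
\bibitem[Kap]{Kap} M. Kapovich, \emph{Hyperbolic Manifolds and Discrete Groups}, Birkh\"auser, 2001.
\bibitem[Le]{Le} B. Leeb, 3-manifolds with(out) metrics of nonpositive curvature, Invent. Math. 122 (1995).
\bibitem[MKS]{MKS} W. Magnus, A. Karrass, D. Solitar, \emph{Combinatorial Group Theory}, Interscience, 1966.
\bibitem[MT]{MT} H. Morton, P. Traczyk, Knots and algebras, in \emph{Contribuciones matem\'aticas en homenaje al profesor D. Antonio Plans Sanz de Bremond}, Zaragoza, 1990.
\bibitem[Mr]{Mr} M. Mroczkowski, Polynomial invariants of links in the projective space, Fund. Math. 184 (2004).
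\bibitem[P1]{P1} J. H. Przytycki, Skein modules of 3-manifolds, Bull. Polish Acad. Sci. Math. 39 (1991); arXiv:math/0611797.
\bibitem[P2]{P2} J. H. Przytycki, Skein module of links in a handlebody, in \emph{Topology '90}, de Gruyter, 1992.
\bibitem[P3]{P3} J. H. Przytycki, Skein modules, arXiv:math/0602264.
\bibitem[Tu]{Tu} V. Turaev, The Conway and Kauffman modules of a solid torus, Zap. Nauchn. Sem. LOMI 167 (1988).
\end{thebibliography}
\end{document}
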